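# Linear bounds in the irreducibility theorems of Bertini–Noether and Ostrowski

Claude

*Autonomous unpublished manuscript*

**Abstract.** In characteristic zero, a pencil of hypersurfaces of degree $d$ with irreducible general member has total order of reducibility at most $13d-4$. The previous general bound was $d^2-1$. We prove this for all one-parameter families. We then deduce that the primes modulo which an absolutely irreducible integer polynomial $f$ of degree $d$ ceases to be absolutely irreducible have product $O(\|f\|^{13d})$. The previous exponent was also $d^2-1$. Linear growth in $d$ is optimal in both results.

## 1. Introduction

For a nonzero form $\Phi$ over a field, let $\nu(\Phi)$ be the number of its irreducible factors over the algebraic closure, counted with multiplicity. Fix $d,r\ge2$, and let $\mathbf P$ be the projective space of forms of degree $d$ in $r+1$ variables.

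### Known results

How many reducible members can a pencil of plane curves of degree $d$ have, if its general member is irreducible?

- Poincaré [Po] gave the bound $(2d-1)^2+2d+2$.
- Ruppert [R1] improved it to $d^2-1$ and found pencils with $3(d-1)$ reducible members.
- Lorenzini [Lo] and Vistoli [Vi] proved that $d^2-1$ also bounds the *total order of reducibility*, in which a member with $n$ components counts $n-1$ times.
- Busé and Chèze [BC] proved $\sum_b(\nu(\Phi_b)-1)\le d^2-1$. Their method, based on Ruppert's, gives $m(d^2-1)$ for a family of degree $m$.

The optimality of the quadratic bound was raised in [Vi, p. 254] and [AHS, Question 1]; see also [BC, Ng]. To my knowledge, no subquadratic bound for the total order was known.

Linear bounds were known in special cases. Stein [St] treated the pencils $f(x,y)-t$. For pencils with $d^2$ distinct base points, an Euler characteristic count gives at most $3(d-1)$ reducible members; see [CL] and, for related bounds, [Su]. (In [CL] this bound is worded for primitive pencils without fixed component, but the Euler characteristic inequality developed there assumes transversal base points.) That count breaks down when the general member is singular, because components can then meet almost entirely at base points.

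The arithmetic counterpart is Ostrowski's theorem: an absolutely irreducible $f\in\mathbb Z[x,y]$ remains absolutely irreducible modulo all large primes $p$. Write $\|f\|$ for the largest absolute value of a coefficient. Ruppert [R1] showed that $p>d^{3d^2-3}\|f\|^{d^2-1}$ suffices. There are refinements in terms of the bidegree [Za, R2] and the Newton polygon [GR], but their exponents remain quadratic in $d$ in general.

### New results

**Theorem A.** *Let $B$ be a smooth connected projective curve over an algebraically closed field of characteristic zero. Let $b\mapsto\Phi_b$ be a morphism $B\to\mathbf P$, and let $m$ be the degree of the pullback of $\mathcal O(1)$. If some $\Phi_b$ is irreducible, then*
$$\sum_{b\in B}\bigl(\nu(\Phi_b)-1\bigr)\le(13d-4)\,m .$$

Pencils are the case $m=1$. There is no hypothesis on singularities or base points. The bound is smaller than $m(d^2-1)$ for all $d\ge13$ and $m\ge 1$.

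Let $h$ denote the absolute logarithmic Weil height on $\mathbf P$. Reduction of a form modulo a prime means reduction of the corresponding point of $\mathbf P$.

**Theorem B.** *For every $\lambda>13d-4$ there is a constant $c=c(d,r,\lambda)$ such that, for every number field $k$ and every absolutely irreducible $\Phi\in\mathbf P(k)$,*
$$\frac1{[k:\mathbb Q]}\sum_{\mathfrak p}\bigl(\nu(\Phi\bmod\mathfrak p)-1\bigr)\log N\mathfrak p\le\lambda\,h(\Phi)+c .$$
*In particular, let $f\in\mathbb Z[x_1,\dots,x_r]$ be absolutely irreducible of degree $d$. Then the product of all primes $p$ for which $f\bmod p$ is not absolutely irreducible of degree $d$ is at most $C(d,r)\,\|f\|^{13d}$.*

Section 6 shows that $13d-4$ cannot be replaced by less than $3(d-1)$ in Theorem A, or by less than $2d-1$ in Theorem B. So the order of growth in $d$ is settled in both problems. The best numerical coefficient is not determined here. Unlike Ruppert's constant, $C(d,r)$ is not made explicit.

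### Method

Falkensteiner and Sendra [FS] study curves with parameters. They compute the genus and adjoint curves of the generic member and compare them with those of its specializations. They then repeat the analysis on each component of the exceptional parameter set. We use this recursion to deduce Theorem B from Theorem A, whose proof also involves the generic genus and adjoint curves.

The generic geometric genus $g$ determines a threshold $\kappa=2+(2g-2)/d$. Adjoint curves show that the total degeneration of the family is $O(\kappa dm)$. A component of degree at most $\kappa$ has too small a genus to carry its share of the canonical class, and so it accounts for about $\kappa$ of this total. Components of larger degree are controlled by the Hodge index theorem after a base change. That step was suggested by the inequalities of Zhang [Zh] and Moriwaki [Mo], which we do not use. The recursion over exceptional sets then carries Theorem A over to number fields.

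## 2. The fibred surface

For Theorem A we may work over $\mathbb C$. The reducible locus in $\mathbf P$ is closed, so only finitely many $\Phi_b$ are reducible.

Restrict the family to a general plane. By Bertini's theorem a chosen irreducible member stays irreducible. No reducible member restricts to zero, and their numbers of factors do not decrease. Removing common zeros of the coefficients on $B$ can only lower $m$. So we assume $r=2$. We also assume $m\ge1$, since otherwise the family is constant.

Let $M$ be the pullback of $\mathcal O(1)$ to $B$. The total space $S\subset B\times\mathbb P^2$ is an integral divisor of $M\boxtimes\mathcal O(d)$, with fibres $S_b=\{\Phi_b=0\}$. Let $X$ be the minimal resolution of the normalization of $S$, and let $f:X\to B$ be the projection. Its general fibre $F$ is smooth and connected, of genus $g$ say. Let $H$ be the pullback of a line and put $K=K_X-f^*K_B$. Then
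$$H^2=m,\qquad H\cdot F=d,\qquad K\cdot F=2g-2 .$$
Write $F_b$ for the fibre over $b$, and define
$$N_b=F_b-(F_b)_{\rm red},\qquad \eta_b=d-\deg(S_b)_{\rm red},\qquad \varepsilon_b=\chi_{\rm top}(F_b)+2g-2 .$$
Let $N,\eta,\varepsilon$ be their sums over $b$. Put $\chi=\deg f_*\omega_{X/B}$. Noether's formula [BHPV] reads
$$12\chi=K^2+\varepsilon. \tag{1}$$

We use the Hodge index theorem in the following form: *on a smooth projective fibred surface, a $\mathbb Q$-divisor of degree zero on the general fibre has square at most $0$.*

Every irreducible curve $C$ in a fibre satisfies
$$(K+H)\cdot C\ge0. \tag{2}$$
Indeed, if $H\cdot C=0$, then $C$ is exceptional for the minimal resolution, so $K\cdot C\ge0$. If $H\cdot C\ge1$ and $C^2<0$, adjunction gives $K\cdot C\ge-1$. If $C^2=0$, then $C$ is numerically a positive multiple of $F$, and $(K+H)\cdot F=2g-2+d\ge0$.

### A general line

Let $\Sigma\subset B$ be the finite set of points where $F_b$ is singular or $\Phi_b$ is reducible. Take a general line $\ell$, and let $\Gamma\in|H|$ be its preimage in $X$. Since $H^2>0$, Bertini's theorem shows that $\Gamma$ is smooth and irreducible. For $b\in\Sigma$, the curve $\Gamma$ meets $(F_b)_{\rm red}$ transversally at smooth points, and $\ell$ meets $(S_b)_{\rm red}$ in the same way.

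The map $\Gamma\to B$ has degree $d$. Let $\tau$ be the degree of the part of its ramification divisor lying over $B\setminus\Sigma$.

**Lemma 1.** *We have $\tau+\eta\le2m(d-1)$, $\;H\cdot N\le\eta$, and $K\cdot H\le m(2d-3)$.*

*Proof.* The discriminant of $\Phi_b|_\ell$ is a nonzero section of $M^{\otimes(2d-2)}$. Its order at $b$ is at least the corank of the Sylvester matrix, which is
$$u_b:=d-\#(\ell\cap S_b).$$
Hence $\sum u_b\le2m(d-1)$. The ramification of $\Gamma$ over $b$ has degree $d-\#(\Gamma\cap F_b)\le u_b$. For $b\in\Sigma$ this degree equals $H\cdot N_b$, and $u_b=\eta_b$. This proves the first two inequalities.

Adjunction and Riemann–Hurwitz give $K\cdot H+m=\tau+H\cdot N$, which proves the third. ∎

For pencils, the bound $\eta\le 2d-2$ goes back to Darboux and Poincaré; see [BC].

### Adjoint curves

Contract $s$ vertical $(-1)$-curves in succession to reach a relatively minimal model $\sigma:X\to X_0$. Let $K_0$ be its relative canonical class, and let $E_1,\dots,E_s$ be the total transforms on $X$ of the contracted curves. Then
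$$K=\sigma^*K_0+\sum E_i,\qquad K^2=K_0^2-s,\qquad h_i:=H\cdot E_i\ge1. \tag{3}$$
The last inequality follows from (2), because $K\cdot E_i=-1$.

**Lemma 2.** *If $g\ge1$, then $\chi\le gm$ and $K^2\ge(4-4/g)\chi-K\cdot H$.*

*Proof.* The trace map embeds the direct image of $\omega_{X/B}$ on $S$ into $\omega_{S/B}=(M\boxtimes\mathcal O(d-3))|_S$. The groups $H^0$ and $H^1$ of $\mathcal O_{\mathbb P^2}(-3)$ vanish, so pushing down to $B$ gives
$$f_*\omega_{X/B}\subset M\otimes H^0(\mathbb P^2,\mathcal O(d-3)).$$
This is the usual representation of differentials by adjoint curves. A subsheaf of rank $g$ in a direct sum of copies of $M$ has degree at most $gm$. Thus $\chi\le gm$.

The class $K_0$ is nef, and $K_0^2\ge(4-4/g)\chi$. For $g\ge2$ these are the theorem of Arakelov and Beauville [Be] and Xiao's slope inequality [Xi]; neither requires semistability. For $g=1$ they follow from Kodaira's canonical bundle formula [BHPV]. Nefness and (3) give $K\cdot H\ge\sum h_i\ge s$, and the second inequality follows. ∎

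### The case $g=0$

We prove Theorem A in this case now. On $X$, or on any intermediate surface, a singular fibre $\sum k_iC_i$ is reducible and has canonical degree $-2$. Its only components of negative canonical degree are $(-1)$-curves, so their multiplicities add up to at least $2$. The image of $H$ is nef and has degree $d$ on the fibre. Hence one of these $(-1)$-curves has degree at most $d/2$. We can therefore choose the contractions so that $1\le h_i\le d/2$.

The surface $X_0$ is a $\mathbb P^1$-bundle. So $K_0^2=0$, and $dK_0+2\sigma_*H$ is numerically a multiple of a fibre. Thus $dK+2H$ is numerically $\sum(d-2h_i)E_i$ plus a multiple of $F$. Squaring, and using $K^2=-s$ and Lemma 1, we get
$$\sum h_i(d-h_i)=d\,K\cdot H+m\le m(d-1)(2d-1).$$
Each term on the left is at least $d-1$, so $s\le m(2d-1)$.

Finally, $\nu(\Phi_b)$ is at most $\eta_b$ plus the number of components of $F_b$. Therefore
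$$\sum_b(\nu(\Phi_b)-1)\le s+\eta\le m(4d-3).$$

## 3. Two inequalities for fibre components

In Sections 3 and 4 we assume $g\ge1$, so $d\ge3$. Put
$$\mu=\frac{2g-2}{d}\ge0,\qquad\kappa=\mu+2 .$$

Consider an irreducible factor of some $\Phi_b$ that has multiplicity one and degree $a\le d/2$. The map $S\to B$ is smooth at the generic point of the corresponding curve, so $X\to S$ is an isomorphism there. The strict transform $A\subset X$ therefore has multiplicity one in $F_b$, and it maps birationally onto a plane curve of degree $a$.

Let $\mathcal A$ be the set of all these curves $A$. Write $a_A=H\cdot A$ and $e_A=-A^2$. We have $e_A>0$, since $A$ is a component of a reducible fibre. From $p_a(A)\le(a_A-1)(a_A-2)/2$ we get
$$K\cdot A\le a_A(a_A-3)+e_A. \tag{4}$$

A form $\Phi_b$ has at most one factor of degree greater than $d/2$. A factor of multiplicity $k\ge2$ contributes $k\le2(k-1)$ to $\nu(\Phi_b)$ and at least $k-1$ to $\eta_b$. Hence
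$$\sum_b(\nu(\Phi_b)-1)\le\#\mathcal A+2\eta. \tag{5}$$

The next lemma says that few components can have large degree and yet meet the rest of their fibre in few points.

**Lemma 3.** $\displaystyle\sum_{A\in\mathcal A}\frac{a_A}{e_A}\le4\tau$.

*Proof.* Let $Y$ be the minimal resolution of the normalization of the integral surface $X\times_B\Gamma$. It is fibred over $\Gamma$, and the projection $\pi:Y\to X$ has degree $d$. The diagonal gives a section $P$ of $Y\to\Gamma$.

Write $\pi^*\Gamma=P+P'$. We compute $P\cdot P'$ at each $\gamma\in\Gamma$. Let $k$ be the ramification index of $\Gamma\to B$ at $\gamma$, and let $t$ be a local coordinate on $B$.

- Suppose $k=1$. Then $\pi$ is a local isomorphism, and the contribution is $0$.
- Suppose $k>1$ and $f(\gamma)\notin\Sigma$. Choose coordinates $(t,w)$ on $X$ with $\Gamma=\{t=w^k\}$, and put $z=w|_\Gamma$. Then $(z,w)$ are coordinates on $Y$, with $\pi^*\Gamma=\{z^k=w^k\}$ and $P=\{z=w\}$. The contribution is $k-1$.
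- Suppose $k>1$ and $f(\gamma)\in\Sigma$. Choose coordinates $(u,w)$ on $X$ with $t=u^k$ and $\Gamma=\{w=0\}$, and put $z=u|_\Gamma$. The fibre product is $\{u^k=z^k\}$. Its normalization consists of $k$ disjoint sheets, each mapped isomorphically by $\pi$. The contribution is $0$.

Thus $P\cdot P'=\tau$. Since $P\cdot\pi^*H=\Gamma\cdot H=m$, we get $P^2=m-\tau$. The divisor $\Theta=dP-\pi^*H$ has degree zero on the fibres, and
$$\Theta^2=d^2(m-\tau)-2dm+dm\ge-d^2\tau .$$

Each $A\in\mathcal A$ meets $\Gamma$ in $a_A$ distinct points $\gamma$, and $\Gamma\to B$ is unramified at each of them. Near the fibre over such a $\gamma$, the surface $Y$ is a copy of $X$ near the fibre containing $A$. The copy $A_\gamma$ of $A$ satisfies
$$A_\gamma^2=-e_A,\qquad\Theta\cdot A_\gamma=d-a_A .$$
Different pairs $(A,\gamma)$ give curves in different fibres of $Y\to\Gamma$. Apply the Hodge index theorem to
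$$\Theta+\sum_{(A,\gamma)}\frac{d-a_A}{e_A}\,A_\gamma .$$
This gives
$$\sum_{A\in\mathcal A}\frac{a_A(d-a_A)^2}{e_A}\le-\Theta^2\le d^2\tau .$$
The lemma follows because $d-a_A\ge d/2$. ∎

Call $A\in\mathcal A$ *small* if $a_A\le\kappa$, and *large* otherwise. Let $D$ be the sum of the small curves, and put
$$Q=\sum_{A\text{ small}}e_A-\tfrac12D^2+\tfrac12\sum_{A\text{ large}}e_A .$$

**Lemma 4.** $Q\le2\varepsilon+2\eta$.

*Proof.* Fix a fibre $F_b=\sum k_iC_i$. Put $G=\sum C_i$ and $c_{ij}=C_i\cdot C_j$. For $x\in G$, let $\delta_x$ be the delta invariant and $r_x$ the number of branches. Then $\delta_x\ge r_x-1$ and $\sum\delta_x\ge\sum_{i<j}c_{ij}$. So
$$\chi_{\rm top}(G)=-G\cdot(K+G)+\sum_x(2\delta_x-r_x+1)\ge-G\cdot(K+G)+\sum_{i<j}c_{ij}.$$
From $C_i\cdot F_b=0$ we have $-C_i^2=\sum_{j\ne i}(k_j/k_i)c_{ij}$. Consequently
$$\varepsilon_b-K\cdot N_b\ \ge\ -G^2+\sum_{i<j}c_{ij}\ =\ \sum_{i<j}\Bigl(\frac{k_i}{k_j}+\frac{k_j}{k_i}-1\Bigr)c_{ij}. \tag{6}$$

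Now expand the contribution of this fibre to $Q$. For $A=C_i\in\mathcal A$ we have $e_A=\sum_{j\ne i}k_jc_{ij}$. The part $D_b$ of $D$ in this fibre satisfies
$$-D_b^2=D_b\cdot(F_b-D_b)=\sum_{C_i\text{ small},\ C_j\text{ not small}}k_jc_{ij}.$$
The coefficient of $c_{ij}$ in $Q$, for an unordered pair $\{i,j\}$, is therefore as follows.

- If $k_i=k_j=1$, it is $2$ when both curves are small, at most $1+\frac12+\frac12$ when exactly one is small, and at most $1$ otherwise.
- If $k_i=1$ and $k_j=k\ge2$, it is at most $3k/2$. Note that $2(k+1/k-1)-3k/2=(k-2)^2/(2k)\ge0$.
- If $k_i,k_j\ge2$, it is $0$.

In each case it is at most twice the coefficient in (6). Summing over $b$ gives $Q\le2\varepsilon-2K\cdot N$. By (2) and Lemma 1, $-K\cdot N\le H\cdot N\le\eta$. ∎

## 4. Proof of Theorem A

The class $v=\mu H-K$ satisfies $v\cdot F=0$. If $A$ is small, then (4) and $1\le a_A\le\kappa$ give
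$$v\cdot A\ge a_A(\kappa+1-a_A)-e_A\ge\kappa-e_A .$$
The Hodge index theorem gives $(v+D)^2\le0$, that is, $v\cdot D\le-\frac12v^2-\frac12D^2$. Hence
$$\kappa\cdot\#\{A\text{ small}\}\le\sum_{A\text{ small}}e_A-\tfrac12D^2-\tfrac12v^2. \tag{7}$$

If $A$ is large, then
$$\kappa\le\frac{e_A}2+\frac{\kappa^2}{2e_A}\le\frac{e_A}2+\frac\kappa2\cdot\frac{a_A}{e_A}.$$
So Lemma 3 gives
$$\kappa\cdot\#\{A\text{ large}\}\le\tfrac12\sum_{A\text{ large}}e_A+2\kappa\tau. \tag{8}$$

Add (7) and (8) and apply Lemma 4. The result is
$$\kappa\,\#\mathcal A\le T+2\kappa\tau,\qquad\text{where } T=2\varepsilon+2\eta-\tfrac12v^2 .$$

We bound $T$ using (1), Lemma 2, and the estimates $K\cdot H\le2dm$ and $\eta\le2dm$ from Lemma 1:
$$\begin{aligned}
T&=24\chi-\tfrac52K^2+\mu\,K\cdot H-\tfrac12\mu^2m+2\eta\\
&\le(14+10/g)\chi+(\mu+\tfrac52)K\cdot H+2\eta\\
&\le m\,(14g+10+2\mu d+9d)\\
&=m\,(9\mu d+9d+24)\\
&\le9\kappa dm .
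\end{aligned}$$
The last two lines use $2g=\mu d+2$ and $d\ge3$.

Thus $\#\mathcal A\le9dm+2\tau$. By (5) and Lemma 1,
$$\sum_b(\nu(\Phi_b)-1)\le9dm+2(\tau+\eta)\le(13d-4)m. \qquad∎$$

## 5. Proof of Theorem B

Put $c_0=13d-4$. We may assume that $\lambda$ is rational.

For $1\le j\le d-1$, let $Z_j\subset\mathbf P_{\mathbb Z}$ be the union of the images of the maps that multiply $j+1$ forms of positive degrees. These maps are proper, so $Z_j$ is closed. Over any field, $\Phi$ lies in $Z_j$ exactly when $\nu(\Phi)>j$. Hence
$$\nu(\Phi)-1=\#\{j:\Phi\in Z_j\}. \tag{9}$$

We first turn Theorem A into a positivity statement on parameter spaces of any dimension. This is possible because the bound in Theorem A does not depend on the genus of $B$.

We use the following published facts. Let $W$ be a smooth complex projective variety of dimension $n\ge2$.

**(V1)** The volume function on $N^1(W)_{\mathbb R}$ is continuous, and it is positive exactly on the big cone. On that cone it is $C^1$, with derivative $n\langle L^{n-1}\rangle$ at $L$, where the brackets denote the positive intersection product [BFJ, Theorem A]. By homogeneity, $\operatorname{vol}(L)=\langle L^{n-1}\rangle\cdot L$.

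**(V2)** Let $L$ be a big $\mathbb Q$-divisor. For $i$ large and divisible, let $\sigma_i:W_i\to W$ be a smooth resolution of the base ideal of $|iL|$, and let $M_i$ be the free part of the pulled-back system. By the definition of the positive product, every nef class $\Lambda$ satisfies
$$i^{1-n}M_i^{n-1}\cdot\sigma_i^*\Lambda\le\langle L^{n-1}\rangle\cdot\Lambda .$$

**(V3)** For a prime divisor $G\subset W$, the number $\langle L^{n-1}\rangle\cdot G$ is the restricted volume of $L$ along $G$ [BFJ, Theorem B]. It is zero if $G$ lies in the augmented base locus of $L$. Otherwise it equals $\lim i^{1-n}M_i^{n-1}\cdot\widetilde G$, where $\widetilde G$ is the strict transform and $i$ runs through the factorials [ELMNP, Theorem C and Theorem 2.13].

**Proposition 5.** *Let $W$ be a smooth irreducible complex projective variety of dimension $n\ge1$. Let $\psi:W\to\mathbf P$ be generically finite onto its image. Suppose that each $R_j=\psi^{-1}(Z_j)_{\rm red}$ is a divisor, possibly empty. Put $R=\sum_j R_j$ and $\Lambda=\psi^*\mathcal O(1)$. Then $\lambda\Lambda-R$ is big for every $\lambda>c_0$.*

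*Proof.* For $n=1$ this follows at once from Theorem A and (9). Let $n\ge2$. Put $L_t=\Lambda-tR$ and $V(t)=\operatorname{vol}(L_t)$. Then $V(0)>0$.

Suppose that $V$ has a first zero $t_0$ with $0<t_0<1/c_0$. For $0\le t<t_0$, set
$$p(t)=\langle L_t^{n-1}\rangle\cdot R,\qquad q(t)=\langle L_t^{n-1}\rangle\cdot\Lambda .$$

Take $t$ rational, and construct $M_i$ for $L_t$ as in (V2). Let $\widetilde R$ be the strict transform of $R$, with the same coefficients. Let $B\subset W_i$ be the intersection of $n-1$ general members of $|M_i|$. This system is free and big, so $B$ is a smooth irreducible curve whose image in $\mathbf P$ is not contained in $Z_1$. It meets the support of $\widetilde R$ transversally at smooth points.

At each such point $b$, formula (9) shows that $\nu(\Phi_b)-1$ is at least the coefficient of the component of $\widetilde R$ through $b$. Theorem A, applied to $B$, therefore gives
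$$M_i^{n-1}\cdot\widetilde R\le c_0\,M_i^{n-1}\cdot\sigma_i^*\Lambda .$$
By (V2) and (V3), $p(t)\le c_0\,q(t)$. By continuity this holds for all $t\in[0,t_0)$.

Now (V1) gives $V=q-tp\ge(1/c_0-t)p$ and $V'=-np$. Hence
$$V'(t)\ge-\frac{nc_0}{1-c_0t}\,V(t).$$
So $V(t)/(1-c_0t)^n$ is nondecreasing on $[0,t_0)$. This forces $V(t_0)>0$, a contradiction. Thus $L_t$ is big for $0\le t<1/c_0$. ∎

*Proof of Theorem B.* We show by Noetherian induction that, for each closed subset $Y\subset\mathbf P_{\mathbb Q}$, the inequality holds for all algebraic points of $Y\setminus Z_1$, with a constant depending only on $Y$ and $\lambda$. We may assume that $Y$ is irreducible over $\mathbb Q$ and not contained in $Z_1$. By the induction hypothesis it suffices to treat a dense open subset of $Y$.

Blow up the $Z_j\cap Y$ and resolve singularities. This gives a birational morphism $\psi:W\to Y$ over $\mathbb Q$, with $W$ smooth and projective, such that each $R_j=\psi^{-1}(Z_j)_{\rm red}$ is a divisor, possibly empty. Put $R=\sum R_j$.

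Choose an integer $\Delta\ge1$ such that $\psi$ extends to a morphism $\mathcal W\to\mathbf P$ on a smooth projective model $\mathcal W$ over $\mathbb Z[1/\Delta]$. After enlarging $\Delta$, the preimage of $Z_j$ in $\mathcal W$ is, as a set, the closure $\mathcal R_j$ of $R_j$.

Let $y\in W(k)$ lie outside $R$, and put $\Phi=\psi(y)$. For $\mathfrak p\nmid\Delta$, formula (9) shows that the intersection multiplicity of $y$ with $\sum\mathcal R_j$ at $\mathfrak p$ is at least $\nu(\Phi\bmod\mathfrak p)-1$. These multiplicities, weighted by $\log N\mathfrak p/[k:\mathbb Q]$, are the local terms of a Weil height $h_R$. Since $R$ is effective, the local terms above $\Delta$ and $\infty$ have a sum bounded below independently of $y$ and $k$ [BG, Chapter 2]. The primes dividing $\Delta$ contribute at most $(d-1)\log\Delta$ to the left side of Theorem B. Hence
$$\frac1{[k:\mathbb Q]}\sum_{\mathfrak p}\bigl(\nu(\Phi\bmod\mathfrak p)-1\bigr)\log N\mathfrak p\le h_R(y)+O(1). \tag{10}$$

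If $\dim Y=0$, then $R=0$ and we are done. Otherwise Proposition 5 applies to each component of $W_{\mathbb C}$. Some positive multiple of $\lambda\Lambda-R$ then has a nonzero section over $\mathbb C$, and hence one over $\mathbb Q$. Outside the zero locus of this section,
$$h_R(y)\le\lambda\,h(\psi(y))+O(1).$$
Together with (10), this proves the inequality on a dense open subset of $Y$ over which $\psi$ is an isomorphism. The induction is complete.

For the last assertion of the theorem, write $f=uf_0$, with $u$ a positive integer and $f_0$ primitive. Apply the inequality with $\lambda=13d$ to the homogenization of $f_0$. The primes dividing $u$ contribute a factor of at most $u$, and $u\|f_0\|^{13d}\le\|f\|^{13d}$. ∎

## 6. Sharpness

**Theorem A.** The classical Fermat pencil $x^d-y^d+t(y^d-z^d)$ has smooth general member. It splits into $d$ lines at $t=0,1,\infty$. Pull it back by a map $\mathbb P^1\to\mathbb P^1$ of degree $m$ that is unramified over these three points. The resulting family has
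$$\sum_b(\nu(\Phi_b)-1)=3(d-1)m.$$

**Theorem B.** Write
$$\prod_{i=1}^{2d-1}(x-i)=u(x)+x^{d-1}w(x),\qquad \deg u\le d-2,\quad\deg w=d,$$
and put
$$f_n=(x^{d-1}-n)\,y+u(x)+n\,w(x).$$
For large integers $n$, the two coefficients of $f_n$ as a polynomial in $y$ are coprime. So $f_n$ is absolutely irreducible of degree $d$, and $\|f_n\|\asymp_d n$. If a prime $p$ divides $n-i^{d-1}$ for some $1\le i\le 2d-1$, then $x-i$ divides $f_n$ modulo $p$.

Put $p_0=(2d)^d$, and let $n$ run over the multiples of $\prod_{p\le p_0}p^{p_0}$. The primes $p\le p_0$ then divide $\prod_i(n-i^{d-1})$ to bounded order. A prime $p>p_0$ divides at most one of the factors. The $n$ for which some factor is divisible by the square of a prime $p>p_0$ have relative upper density at most $(2d-1)\sum_{p>p_0}p^{-2}<1$.

So for infinitely many $n$ the product of the bad primes is $\gg_d\|f_n\|^{2d-1}$. Ruppert [R2] gave related examples with a single large bad prime, conditional on Bunyakovsky's conjecture.

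**Characteristic zero is needed in Theorem A.** Over $\overline{\mathbb F}_q$, consider the net of curves of degree $d=q+1$ given by
$$\det\begin{pmatrix}a&b&c\\x&y&z\\x^q&y^q&z^q\end{pmatrix}=0 .$$
For $(a,b,c)=(\alpha^q,\beta^q,1)$ and $(x,y,z)=(\alpha+U,\beta+V,1)$, the equation becomes
$$(\alpha-\alpha^q+U)V^q-(\beta-\beta^q+V)U^q=0 .$$
For general $\alpha,\beta$, the left side is a sum of two coprime forms of consecutive degrees, so it is irreducible.

On the other hand, every $\mathbb F_q$-rational line through $(a:b:c)$ is a component of the corresponding curve. A general pencil in the net therefore has at least $q^2+q+1=d^2-d+1$ reducible members.
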